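# Superrigidity of the spectra of simple C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a class of groups Γ for which the spectrum of the simple exact C\*-algebra $M_{2^\infty}^{\otimes\Gamma}\rtimes_r\Gamma$ remembers Γ up to bi-embeddability: one such spectrum Borel reduces to another exactly when the first group embeds in the second. Consequently there are continuum many pairwise incomparable spectra of simple exact C\*-algebras, and every analytic quasi-order is realized by reducibility of such spectra. We also prove that no exact C\*-algebra has a spectrum of maximal complexity, which completes the solution of a problem in Farah's work.

## 1. Introduction

For a separable C\*-algebra $A$, let $P(A)$ be the Polish space of pure states, and write $\varphi\sim\psi$ if the GNS representations are unitarily equivalent. The spectrum is $\widehat A=P(A)/{\sim}$. Write $\widehat A\le\widehat B$ if there is a Borel map $f:P(A)\to P(B)$ with $\varphi\sim\psi\iff f(\varphi)\sim f(\psi)$. Write $\widehat A\cong\widehat B$ if there is a bijection of spectra with Borel lifts in both directions. This is equivalent to $\widehat A\le\widehat B\le\widehat A$ [Lu2, §2].

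### Known results

Lupini [Lu1] proved that unitary equivalence of automorphisms of a unital separable C\*-algebra is either smooth or not classifiable by countable structures. His model was the same dichotomy for spectra [Gl, KLP, Fa]. Such dichotomies leave open how much the nonsmooth classification problem depends on the algebra.

For spectra, Dixmier asked in 1967 whether all simple separable non-type-I algebras give the same Borel structure. Farah asked whether the complexity increases from nuclear to exact to nonexact algebras, and what $\widehat A\le\widehat B$ implies about $A$ and $B$ [Fa, Problems 9 and 10].

Elliott [El] showed that all non-type-I AF algebras have isomorphic spectra, and Thomas [Th] showed the same for duals of countable non-type-I amenable groups. The best results so far are due to Lupini [Lu2]:

- All separable nuclear non-type-I algebras have isomorphic spectra.
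- A simple exact crossed product by $SL_3(\mathbb Z)$ has a strictly larger spectrum.
- The largest spectrum, that of $C^*(F_\infty)$, is attained by a simple algebra.

This answers Dixmier's question and the nuclear-to-exact half of Farah's Problem 9 by separating two nonsmooth spectra. It does not separate any two spectra above the nuclear one. Lupini also shows that Borel lifts are essential: under the continuum hypothesis all nonsmooth spectra are isomorphic as bare measurable spaces.

### New results

Throughout, abstract groups and trees are countable, and actions on trees have no inversions. A pair $(\Sigma,\Sigma_0)$ has *relative property (T)* if positive definite functions converging pointwise to 1 on Σ converge uniformly on $\Sigma_0$. This is equivalent to the usual definition [Jo]. An infinite subgroup $\Sigma\le\Gamma$ is *wq-normal* if, whenever $\Sigma\le\Delta\lneq\Gamma$, some $g\notin\Delta$ has $g\Delta g^{-1}\cap\Delta$ infinite.

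**Definition.**

- A group is *small* if it acts on a tree with amenable vertex stabilizers, or has a homomorphism to $PSL_2(\mathbb R)^2$ with amenable kernel and discrete image.
- A torsion-free group Λ is *tame* if it acts on a tree with small vertex stabilizers and amenable edge stabilizers, and for some $k\geq 1$ one has $\Lambda_v\cap\Lambda_w=1$ whenever $d(v,w)>k$.
- A *rigid chain* is a chain $\Sigma_1\le\Sigma_2\le\Gamma$ of infinite groups such that $(\Sigma_2,\Sigma_1)$ and $(\Gamma,\Sigma_2)$ have relative property (T).
- Γ is *admissible* if it is tame, has no nontrivial amenable normal subgroup, and has a rigid chain with $\Sigma_1$ wq-normal in Γ.

Fix $C$ to be either the CAR algebra $M_{2^\infty}$ or $C(2^{\mathbb N})$, and form the Bernoulli crossed product
$$\mathcal A(\Gamma)=C^{\otimes\Gamma}\rtimes_r\Gamma .$$
In the first case this algebra is simple [Ki]. In the second its spectrum is the tempered dual of $(\bigoplus_{\mathbb N}\mathbb Z/2)\wr\Gamma$. If Γ is tame, then Γ and $\mathcal A(\Gamma)$ are exact, by the standard permanence properties [BO].

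**Theorem A.** *For admissible groups Γ and Λ,*
$$\widehat{\mathcal A(\Gamma)}\le\widehat{\mathcal A(\Lambda)}\iff\Gamma\text{ embeds in }\Lambda .$$
*In particular, the two spectra are isomorphic if and only if the groups are bi-embeddable.*

**Theorem B.** *To each countable torsion-free abelian group $H$ of infinite rank one can explicitly associate a simple, separable, unital, exact C\*-algebra $B_H$ such that $\widehat{B_H}\le\widehat{B_{H'}}$ if and only if $H$ embeds in $H'$. Consequently:*

1. *The order $(\mathcal P(\mathbb N),\subseteq)$ embeds in the reducibility order of these spectra. In particular, continuum many of them are pairwise incomparable.*
2. *For every analytic quasi-order $R$ there is a Borel map $z\mapsto H_z$ with $z\,R\,z'\iff\widehat{B_{H_z}}\le\widehat{B_{H_{z'}}}$. Thus the relation $\widehat{B_H}\cong\widehat{B_{H'}}$ is a complete analytic equivalence relation.*

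*The same conclusions hold for tempered duals of countable exact groups.*

**Theorem C.** *There is a countable Borel equivalence relation that Borel reduces to the spectrum of a simple separable C\*-algebra, but not to the spectrum of any separable exact C\*-algebra. Hence every separable exact algebra has spectrum strictly below that of $C^*(F_\infty)$.*

Theorem C settles the remaining half of Farah's Problem 9. Theorem A answers his Problem 10 for the algebras $\mathcal A(\Gamma)$.

The difficulty in Theorem A is that a reduction may use arbitrary irreducible representations of the target. These carry no trace and need not be induced. Theorem 5.1 shows that a sufficiently rigid family of them must be induced from the coefficient algebra.

The proof adapts Popa's deformation/rigidity method, especially its form for amalgams [IPP], to fields of irreducible representations. The Hilbert–Schmidt field of Section 3 and the argument of Lemma 3.1 appear in [Lu2]. We also use ideas of Pytlik–Szwarc [PS] and De Cannière–Haagerup [DH].

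## 2. Fidelity

For a von Neumann algebra $\mathcal P$ on a Hilbert space, put
$$\mathsf F_{\mathcal P}(\xi,\eta)=\sup\{|\langle a\xi,\eta\rangle|:a\in\mathcal P,\ \|a\|\le1\}.$$
If $\mathcal P$ is generated by a represented C\*-algebra, Kaplansky's theorem lets us take the supremum over the unit ball of that algebra.

Let $\xi^\natural$ be the vector in the positive cone of the standard form $L^2(\mathcal P')$ that represents the vector functional of ξ on the commutant $\mathcal P'$. We use the standard fidelity inequalities
$$\langle\xi^\natural,\eta^\natural\rangle\le \mathsf F_{\mathcal P}(\xi,\eta)\le\big(\|\xi\|\,\|\eta\|\,\langle\xi^\natural,\eta^\natural\rangle\big)^{1/2}.\tag{1}$$
To see them, note that $\mathsf F_{\mathcal P}(\xi,\eta)$ is a supremum over contractive $\mathcal P'$-module maps between the cyclic modules generated by ξ and η. It can therefore be computed in the standard form. With $a=\xi^\natural$ and $b=\eta^\natural$, it equals $\|ba\|_1$ in Haagerup's $L^p$-spaces. Hölder's inequality gives
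$$\operatorname{tr}(ba)\le\|ba\|_1\le\|b^{1/2}\|_4\,\|b^{1/2}a^{1/2}\|_2\,\|a^{1/2}\|_4,$$
which is (1).

Suppose a unitary representation $U$ of Σ normalizes $\mathcal P$. Then Σ acts canonically on $L^2(\mathcal P')$, preserving the cone, and $\gamma\cdot\xi^\natural=(U_\gamma\xi)^\natural$.

**Lemma 2.1.** *Let $U$ normalize countably many von Neumann algebras $\mathcal P_i$ on a separable Hilbert space. If no $\mathcal P_i'$ has a Σ-invariant normal state, there are $\gamma_n\in\Sigma$ with $\mathsf F_{\mathcal P_i}(\xi,U_{\gamma_n}\eta)\to0$ for all $i,\xi,\eta$.*

*Proof.* Given finitely many indices $i$ and vectors $\xi_j$, let ζ be the sum of all the corresponding $\xi_j^\natural$ in $\bigoplus_iL^2(\mathcal P_i')$. The element of least norm in the closed convex hull of $\Sigma\zeta$ is invariant and positive, so it is zero. Hence $\inf_\gamma\langle\zeta,\gamma\zeta\rangle=0$. All terms in the expansion of this inner product are nonnegative. Apply (1) and diagonalize over a countable dense set of vectors. ∎

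Call a unit vector ξ *Σ-invariant over $\mathcal P$* if its state on $\mathcal P'$ is Σ-invariant. Then ξ and $U_\gamma\xi$ give the same state on $\mathcal P'$, so
$$U_\gamma\xi=w_\gamma\xi\quad\text{for a partial isometry }w_\gamma\in\mathcal P\qquad(\gamma\in\Sigma).\tag{2}$$

If $\mathcal P$ is properly infinite, every normal state $\sum_j\langle\,\cdot\,\xi_j,\xi_j\rangle$ of $\mathcal P'$ is a vector state: use $\sum_js_j\xi_j$, where the $s_j\in\mathcal P$ are isometries with orthogonal ranges.

## 3. Homomorphisms into a spectrum

Let Γ act on a standard probability space $(X,\mu)$, preserving μ, and let $A$ be separable and unital. A *homomorphism into $\widehat A$* is a Borel map $x\mapsto\varphi_x\in P(A)$ with $\varphi_{\gamma x}\sim\varphi_x$ almost everywhere, for each γ. It is *trivial* if almost all $\varphi_x$ lie in one class. We discard invariant null sets freely.

Fix a homomorphism, with GNS field $(H_x,\pi_x)$. Put
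$$\mathcal H=\int^\oplus H_x\otimes\overline{H_x}\otimes\ell^2\,d\mu,\qquad\mathcal M=\int^\oplus B(H_x)\otimes1\otimes1\,d\mu,\qquad\mathcal R=\mathcal M'.$$
The algebra $A$ is represented in $\mathcal M$, and irreducibility gives $A'\cap\mathcal M=L^\infty(X)$.

Choose measurably unitary intertwiners $w(\gamma,x):H_x\to H_{\gamma x}$. They are unique up to scalars, so the fibre maps $w\otimes\bar w\otimes1$ define a unitary representation $U$ of Γ on $\mathcal H$. It commutes with $A$ and normalizes $\mathcal M$ and $\mathcal R$.

For a unital subalgebra $B\subseteq A$, set $\widetilde B=B\otimes_{\min}\mathcal R$. This algebra acts on $\mathcal H$, because $B$ and $\mathcal R$ act on different tensor legs in each fibre. Its weak closure is properly infinite and has commutant $B'\cap\mathcal M$. The notation $\mathsf F_B$ and the phrase "invariant over $B$" refer to this weak closure.

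For $\Sigma\le\Gamma$, write
$$\Sigma\prec B$$
if $B'\cap\mathcal M$ has a Σ-invariant normal state. Equivalently, some vector is Σ-invariant over $B$. The measure μ shows that $\Gamma\prec A$.

**Lemma 3.1.** *If Σ acts ergodically and $\Sigma\prec\mathbb C$, the homomorphism is trivial.*

*Proof.* An invariant normal state on $\mathcal M$ is an equivariant field $h_x$ of positive trace-class operators. The functionals $\operatorname{Tr}(h_x\pi_x(\cdot))$ on $A$ are constant along Σ-orbits, hence almost everywhere equal to one nonzero functional. Inequivalent irreducible representations have no nonzero normal positive functional in common. ∎

**Lemma 3.2.** *Suppose $\Sigma\prec B$ and $(\Sigma,\Sigma_0)$ has relative property (T). Let $\theta_n:B\to B$ be unital completely positive (u.c.p.) maps converging pointwise in norm to the identity. Then, for some $n$ and some unit vector ξ,*
$$\sup_{b\in\widetilde B,\ \|b\|\le1}|\langle(\theta_n\otimes\mathrm{id})(b)\xi,U_\gamma\xi\rangle|\ge\tfrac12\qquad\text{for all }\gamma\in\Sigma_0.\tag{3}$$
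*If $B$ is nuclear, then $\Sigma_0\prec\mathbb C$.*

*Proof.* Take ξ that is Σ-invariant over $B$. On the Stinespring space $B\otimes_{\theta_n}\mathcal H$, let $B$ act on the first leg, and let $\mathcal R$ and $U$ act on the second. The functionals of the vectors $c\otimes\eta$ are $b\mapsto\langle(\theta_n\otimes\mathrm{id})(c^*bc)\eta,\eta\rangle$, which are continuous for the minimal tensor norm. So we obtain a representation of $\widetilde B$ whose image is normalized by $U$.

Put $\xi_n=1\otimes\xi$. The left side of (3) is $\mathsf F(\xi_n,U_\gamma\xi_n)$ in this representation. By (2) and Kaplansky's theorem, it tends to 1 for each $\gamma\in\Sigma$. By (1), the positive definite functions $\langle\xi_n^\natural,\gamma\xi_n^\natural\rangle$ tend to 1 pointwise on Σ, hence uniformly on $\Sigma_0$. Another application of (1) gives (3).

If $B$ is nuclear, take the $\theta_n$ of finite rank, and write the chosen one as $\sum_jf_j(\cdot)b_j$ with $f_j\in B^*$. The slice map $f_j\otimes\mathrm{id}$ has norm $\|f_j\|$. So (3) gives $\sum_j\|f_j\|\,\mathsf F_{\mathbb C}(b_j\xi,U_\gamma\xi)\ge\frac12$ on $\Sigma_0$. Apply Lemma 2.1. ∎

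## 4. Crossed products and trees

Now let $A=N\rtimes_r\Lambda$, with $N$ unital and canonical unitaries $u_g$. For $L\le\Lambda$, put $A_L=N\rtimes_rL$, so that $\widetilde A_L=\widetilde N\rtimes_rL$. Let $E_L$ be the canonical expectation onto $\widetilde A_L$.

We use two standard facts [BO].

- A Herz–Schur multiplier $f$ on $L$ defines a map $au_g\mapsto f(g)au_g$ on any reduced crossed product by $L$, of norm at most the multiplier norm of $f$. The map is u.c.p. if $f$ is positive definite and $f(1)=1$.
- By Fell absorption, a representation of $\widetilde A_L$ tensored with a unitary representation of $L$ is again a representation of $\widetilde A_L$.

Consider a bounded sequence $(\eta_n)$ in any representation of $\widetilde A_L$. Call it *reachable* if $\|\eta_n-b_n\xi\|\to0$ for a fixed vector ξ and contractions $b_n\in\widetilde A_L$. For $L'\le L$, call it *$L'$-null* if
$$\sup\{|\langle a\zeta,\eta_n\rangle|:a\in\widetilde A_{L'},\ \|a\|\le1\}\to0\quad\text{for every }\zeta .$$
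Both properties are preserved by bounded intertwiners.

**Lemma 4.1.** *Let $(Q_i)$ be pairwise orthogonal projections indexed by an $L$-set, commuting with $\widetilde N$, with $u_gQ_iu_g^*=Q_{gi}$. If $(\eta_n)$ is reachable and $L_i$-null, where $L_i$ is the stabilizer of $i$, then $\|Q_i\eta_n\|\to0$.*

*Proof.* Checking on monomials shows that $Q_ibQ_j=0$ if $i\notin Lj$, and that
$$Q_ibQ_j=E_{L_i}(bu_g^*)\,u_gQ_j\quad\text{if }i=gj .$$
Hence $\langle Q_ib_nQ_j\xi,\eta_n\rangle\to0$ for each $j$. The projection $\sum_jQ_j$ commutes with $\widetilde A_L$, so $Q_ib_n\xi=\sum_jQ_ib_nQ_j\xi$, with convergence uniform in $n$. Thus $\|Q_i\eta_n\|^2=\langle Q_ib_n\xi,\eta_n\rangle+o(1)\to0$. ∎

Let $L$ act on a tree $T$. Let $\overline T$ be the compact metrizable space of vertices and ends, with the topology generated by half-trees [BO, §5.2]. We have
$$\widetilde A_L\subseteq(\widetilde N\otimes C(\overline T))\rtimes_rL .$$
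So $\mathcal H$ is an $\widetilde A_L$-subrepresentation of some representation $\mathcal H^+$ of the larger algebra. Bounded Borel functions on $\overline T$ act on $\mathcal H^+$ covariantly and commute with $\widetilde N$. We do not extend $U$ to $\mathcal H^+$.

For $0<t<1$, let $K_t$ be the representation of $L$ spanned by vectors $k_v$, $v\in T$, with $\langle k_v,k_w\rangle=t^{d(v,w)}$ and $gk_v=k_{gv}$.

**Lemma 4.2.** *Suppose that in the representation $\mathcal H\otimes K_t$ of $\widetilde A_L$ some vector $\zeta_0$ satisfies $\inf_{\gamma\in\Sigma}\mathsf F(\zeta_0,(U_\gamma\otimes1)\zeta_0)>0$. Then $\Sigma\prec A_{L_v}$ for some vertex $v$.*

*Proof.* By Lemma 2.1 there is a unit vector $\zeta\in\mathcal H\otimes K_t$ that is Σ-invariant over the weak closure of $\widetilde A_L$.

Suppose the conclusion fails. Lemma 2.1 gives $\gamma_n\in\Sigma$ such that $(U_{\gamma_n}\xi)$ is $L_v$-null for every $\xi\in\mathcal H$ and every $v$. The sequence $\eta_n=(U_{\gamma_n}\otimes1)\zeta$ is reachable by (2). It is also $L_v$-null for every $v$. Indeed, this can be checked on elementary tensors, where it holds because coefficients of $K_t$ are bounded multipliers of $\widetilde A_{L_v}$.

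For $v\in T$ and $\omega\in\overline T$, let $v=v_0,v_1,\dots$ be the geodesic from $v$ to ω. Define a unit vector $f_v^\omega\in\ell^2(T)$, supported on this geodesic, by
$$f_v^\omega(v_j)=\begin{cases}\sqrt{1-t^2}\;t^j,&v_j\ne\omega,\\ t^j,&v_j=\omega.\end{cases}$$
Geodesics to ω merge, so $\langle f_v^\omega,f_w^\omega\rangle=t^{d(v,w)}$. Let $f_{v,y}$ be the Borel function $\omega\mapsto f_v^\omega(y)$. Then
$$W(\xi\otimes k_v)=\sum_{y\in T}f_{v,y}\,\xi\otimes\delta_y$$
defines an isometric intertwiner $\mathcal H\otimes K_t\to\mathcal H^+\otimes\ell^2(T)$. For a finite subtree $S$, let $Q_S$ be the projection onto $\mathcal H^+\otimes\ell^2(S)$. Lemma 4.1 gives $Q_SW\eta_n\to0$.

On the other hand,
$$\|Q_SW\eta\|^2\ge(1-t^2)\|\eta\|^2\qquad\text{for }\eta\in\mathcal H\otimes\operatorname{span}\{k_v:v\in S\}.\tag{4}$$
This is an inequality between finite matrices of Borel functions, so it suffices to check it for each ω. If $\omega\in S$, all $f_v^\omega$ with $v\in S$ are supported in $S$. Otherwise their geodesics leave $S$ at a common vertex $s\in S$. From $s$ onwards, any linear combination of them is a multiple of $f_s^\omega$, which has the fraction $1-t^2$ of its squared norm at $s$. This proves (4).

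The subspaces in (4) are $U\otimes1$-invariant and have dense union. Choose $S$ so that ζ is within ε of the corresponding subspace. Then $\|Q_SW\eta_n\|\ge\sqrt{1-t^2}(1-\varepsilon)-\varepsilon$ for all $n$. For small ε this is a contradiction. ∎

**Lemma 4.3.** *Suppose $\Sigma\prec A_L$ and $(\Sigma,\Sigma_0)$ has relative property (T).*

1. *If $L$ acts on a tree, then $\Sigma_0\prec A_{L_v}$ for some vertex $v$.*
2. *If $L$ is small, then $\Sigma_0\prec A_{L_0}$ for some amenable $L_0\le L$.*

*Proof.* For part 1, fix a vertex $o$ and apply Lemma 3.2 to the multipliers $t^{d(o,go)}$ as $t\to1$. Inequality (3) is the hypothesis of Lemma 4.2 for $\Sigma_0$ and $\zeta_0=\xi\otimes k_o$.

For part 2, it remains to treat the case where $L_0$ is amenable and normal and $L/L_0$ is discrete in $PSL_2(\mathbb R)^2$. On the unit disc, for $\sigma=\operatorname{Re}s>0$, put
$$h_s(z,w)=(1-|z|^2)^{s/2}(1-|w|^2)^{s/2}(1-z\bar w)^{-s}.$$
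Expand $(1-z\bar w)^{-s}=\sum_n\frac{(s)_n}{n!}z^n\bar w^n$. The rising factorials satisfy $|(s)_n|\le c(s)(\sigma)_n$, where $c(s)=\prod_{j\ge0}|s+j|/(\sigma+j)$ is locally bounded. Hence $h_s$ has Schur multiplier norm at most $c(s)$, and it is positive definite for real $s$.

The kernel $h_s(z,w)h_s(w,z)=\cosh(d(z,w)/2)^{-2s}$ is invariant under $PSL_2(\mathbb R)$. Taking the product over the two discs and restricting to an orbit gives Herz–Schur multipliers $f_s$ on $L/L_0$. They are positive definite for real $s$ and tend to 1 as $s\downarrow0$.

The map $s\mapsto f_s$ is pointwise holomorphic and locally bounded in multiplier norm, so it is norm-holomorphic by Cauchy's estimates. For large σ we have $f_s\in\ell^1(L/L_0)$, since discrete orbits grow at most exponentially. By analytic continuation, every $f_s$ lies in the multiplier-norm closure of the finitely supported functions.

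Apply Lemma 3.2 to the pullbacks of $f_s$ to $L$. Approximate the resulting multiplier within $\frac14$ by a finite sum $\sum_gc_g1_{L_0g}$, which acts by $b\mapsto\sum_gc_gE_{L_0}(bu_g^*)u_g$. We get $\sum_g|c_g|\,\mathsf F_{A_{L_0}}(u_g\xi,U_\gamma\xi)\ge\frac14$ on $\Sigma_0$. Apply Lemma 2.1. ∎

**Lemma 4.4.** *Let Λ act on a tree, and suppose $\Sigma\not\prec A_{\Lambda_e}$ for every edge $e$. If $v\ne w$, and $\xi,\eta$ are Σ-invariant over $A_{\Lambda_v},A_{\Lambda_w}$ respectively, then $\xi\perp\eta$.*

*Proof.* Choose $\gamma_n$ from Lemma 2.1 for all the edge algebras. In $\mathcal H^+$, the half-trees branching from $v$ give orthogonal projections permuted by $\Lambda_v$, whose stabilizers are edge groups. Let $Q$ be the projection of the one containing $w$. By (2) and Lemma 4.1, $QU_{\gamma_n}\xi\to0$.

Likewise $Q'U_{\gamma_n}\eta\to0$, where $Q'$ corresponds to the half-tree branching from $w$ that contains $v$. These two half-trees cover $\overline T$, so $(1-Q)(1-Q')=0$. Therefore $\langle\xi,\eta\rangle=\langle U_{\gamma_n}\xi,U_{\gamma_n}\eta\rangle\to0$. ∎

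## 5. Rigid families of irreducible representations are induced

Let $E:N\rtimes_r\Lambda\to N$ be the canonical expectation. Call $\psi\in P(N)$ *free* if $g\psi\not\sim\psi$ for all $g\ne1$.

The GNS representation of $\psi\circ E$ restricts to $\bigoplus_g\pi_{g\psi}$ on $N$. By Schur's lemma, $\psi\circ E$ is pure when ψ is free. For free $\psi,\psi'$, we have $\psi\circ E\sim\psi'\circ E$ exactly when $\psi'\sim g\psi$ for some $g$, and this $g$ is unique.

**Theorem 5.1.** *Let $\Sigma_1\le\Sigma_2\le\Gamma$ be a rigid chain, and let Γ preserve $(X,\mu)$ with $\Sigma_1$ ergodic. Let a tame group Λ act on a separable unital nuclear C\*-algebra $N$. For every nontrivial homomorphism $x\mapsto\varphi_x$ into the spectrum of $N\rtimes_r\Lambda$, there are a Borel family of free states $\psi_x\in P(N)$ and a measurable cocycle $c:\Gamma\times X\to\Lambda$ such that, almost everywhere,*
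$$\varphi_x\sim\psi_x\circ E,\qquad\psi_{\gamma x}\sim c(\gamma,x)\psi_x .$$

*Proof.* Let $T$ and $k$ witness tameness.

**Step 1: locating the chain.** By Lemma 3.1, $\Sigma_1\not\prec\mathbb C$. If $L$ is amenable, then $A_L$ is nuclear, so Lemma 3.2 gives $\Sigma_2\not\prec A_L$. Lemma 4.3(2) now gives
$$\Gamma\not\prec A_{\Lambda_v}\quad\text{for every vertex }v.\tag{5}$$
However, $\Gamma\prec A$, so Lemma 4.3(1) gives $\Sigma_2\prec A_{\Lambda_v}$ for some $v$.

**Step 2: systems of imprimitivity.** Let $p_v$ be the projection onto the closed span of the vectors that are $\Sigma_2$-invariant over $A_{\Lambda_v}$. This set of vectors is preserved by $U(\Sigma_2)$ and by the unitaries in the weak closure of $\widetilde A_{\Lambda_v}$. Hence $p_v\in A_{\Lambda_v}'\cap\mathcal M$, and $p_v$ is $\Sigma_2$-invariant. Also $u_gp_vu_g^*=p_{gv}$.

By Lemma 4.4 the $p_v$ are pairwise orthogonal. Their sum is a nonzero $\Sigma_2$-invariant projection in $A'\cap\mathcal M=L^\infty(X)$, so it equals 1.

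For $\gamma\in\Gamma$, put $p_v^\gamma=U_\gamma p_vU_\gamma^*$. These projections form another Λ-equivariant partition of unity in $N'\cap\mathcal M$.

**Step 3: two of the systems are far apart.** We claim that $p_vp_w^\gamma\ne0$ for some $\gamma,v,w$ with $d(v,w)>k$.

Suppose not. Define isometric $\widetilde A$-intertwiners $\mathcal H\to\mathcal H\otimes K_t$ by
$$V_t\xi=\sum_vp_v\xi\otimes k_v,\qquad V_t^\gamma\xi=\sum_vp_v^\gamma\xi\otimes k_v .$$
Then $(U_\gamma\otimes1)V_t=V_t^\gamma U_\gamma$. Take unit vectors $\xi,\eta$ for which only finitely many $p_v\xi$ and $p_w^\gamma\eta$ are nonzero. The function
$$t\mapsto\langle V_t\xi,V_t^\gamma\eta\rangle=\sum_{v,w}t^{d(v,w)}\langle p_v\xi,p_w^\gamma\eta\rangle$$
is a polynomial of degree at most $k$. It is bounded by 1 on $[0,1]$ and equals $\langle\xi,\eta\rangle$ at $t=1$. Markov's polynomial inequality bounds its derivative by $2k^2$. So for $t=1-1/(4k^2)$,
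$$\|(V_t^\gamma)^*V_t-1\|\le\tfrac12\qquad\text{for all }\gamma\in\Gamma .$$

Now let ξ be Γ-invariant over $A$. For $b\in\widetilde A$,
$$\langle bV_t\xi,(U_\gamma\otimes1)V_t\xi\rangle=\langle V_tb\xi,V_t^\gamma U_\gamma\xi\rangle .$$
By (2), there are contractions $b$ with $b\xi$ arbitrarily close to $U_\gamma\xi$. Thus $\mathsf F(V_t\xi,(U_\gamma\otimes1)V_t\xi)\ge\frac12$ for all γ. Lemma 4.2 then contradicts (5), proving the claim.

Choose $\gamma,v,w$ as in the claim and put $h=p_w^\gamma p_vp_w^\gamma\ne0$. The pairs $(gv,gw)$, $g\in\Lambda$, are distinct, so
$$\sum_{g\in\Lambda}u_ghu_g^*\le\sum_{v',w'}p_{w'}^\gamma p_{v'}p_{w'}^\gamma=1 .$$
Hence, for $x$ in a set of positive measure, $\pi_x(N)'$ contains a nonzero positive element whose Λ-translates have bounded sum.

**Step 4: such a representation is induced.** Fix such an $x$ and put $\mathcal C=\pi_x(N)'$. The Λ-fixed elements of $\mathcal C$ are scalars.

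Taking a spectral projection, we find a nonzero projection $e\in\mathcal C$ for which $\sum_gu_geu_g^*$ is bounded, hence a scalar $m(e)$. The function $m$ is additive on subprojections of $e$, and is at least 1 on each nonzero one. We may therefore assume that $e$ is minimal.

Let $z$ be the central support of $e$, so that $\mathcal Cz\cong B(K)$ for a Hilbert space $K$. The distinct translates of $z$ are orthogonal and sum to 1. The stabilizer $L$ of $z$ acts on $B(K)$ through a projective representation ρ. This representation is irreducible, because an $L$-fixed element $a\in\mathcal Cz$ gives the Λ-fixed element $\sum_{g\in\Lambda/L}u_gau_g^*$. Moreover,
$$\sum_{g\in L}\rho(g)e\rho(g)^*=m(e)1_K .$$
Since $e$ has rank one on $K$, this identity embeds ρ in a twisted regular representation of $L$. Twisted group von Neumann algebras are finite, so $\dim K<\infty$. Taking traces gives $|L|=m(e)\dim K<\infty$. As Λ is torsion-free, $L=1$, and so $K=\mathbb C$.

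Thus $N$ acts irreducibly on $zH_x$, and the translates of this representation are pairwise inequivalent. A unit vector in $zH_x$ defines a state $\psi\circ E$ with ψ free.

**Step 5: selection.** The set of $x$ such that $\varphi_x\sim\psi\circ E$ for some free ψ is analytic and invariant. It has positive measure, so it is conull. The Jankov–von Neumann theorem gives a choice $x\mapsto\psi_x$ that is Borel on a conull set. Let $c(\gamma,x)$ be the unique $g$ with $\psi_{\gamma x}\sim g\psi_x$. Uniqueness gives the cocycle identity. ∎

## 6. Proof of Theorem A

We need one more obstruction. It is analogous to the spectral gap argument for the $\ell^p$ equivalence relations in [Wa].

**Lemma 6.1.** *If an ergodic probability-preserving action of Δ has spectral gap, every homomorphism $x\mapsto\psi_x$ into the spectrum of $M_{2^\infty}$ is trivial.*

*Proof.* Write $M_{2^\infty}=\bigotimes_{i\ge1}M_2$. For $n<m\le\infty$, let $d_{n,m}(x,y)$ be the norm of $\psi_x-\psi_y$ on the tensor product of the factors $n<i\le m$.

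If $\psi_x\sim\psi_y$, then $d_{n,\infty}(x,y)\to0$, because a unitary conjugating the two states can be approximated in finitely many factors. If $\psi_x\not\sim\psi_y$, their restrictions to each tail are disjoint, so $d_{n,\infty}(x,y)=2$.

For finite $m$, let $f(x)$ be the square root of the density matrix of $\psi_x$ on these factors. The Powers–Størmer inequalities give
$$\tfrac14d_{n,m}(x,y)^2\le\|f(x)-f(y)\|_2^2\le d_{n,m}(x,y).$$
Spectral gap, applied to $f$, gives a finite set $S\subseteq\Delta$ and a constant κ, both independent of $n$ and $m$, such that
$$\tfrac14\iint d_{n,m}(x,y)^2\,d\mu\,d\mu\le\kappa\sum_{s\in S}\int d_{n,\infty}(x,sx)\,d\mu .$$
Let $m\to\infty$ and then $n\to\infty$. We conclude that $\psi_x\sim\psi_y$ for almost all $(x,y)$. ∎

Fix a continuous family $(\chi_s)_{s\in2^{\mathbb N}}$ of pairwise inequivalent pure states of $C$. For $C(2^{\mathbb N})$ take the point evaluations. For $M_{2^\infty}$ take infinite tensor powers of distinct pure states of $M_2$.

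Let $X$ be the free part of the shift $(2^{\mathbb N})^\Gamma$, with the product of an atomless measure. Put $\chi_x=\bigotimes_{g}\chi_{x(g)}$. Restricting to single coordinates shows that these states are pairwise inequivalent, so they are free. Consequently,
$$x\mapsto\chi_x\circ E\ \text{ reduces the orbit relation on }X\text{ to }\widehat{\mathcal A(\Gamma)}.\tag{6}$$

**A reduction gives an embedding.** Compose (6) with a reduction $\widehat{\mathcal A(\Gamma)}\le\widehat{\mathcal A(\Lambda)}$. Orbits are null, so the resulting homomorphism is nontrivial. The action is mixing, so Theorem 5.1 applies and gives $\psi_x$ and $c$.

Popa's cocycle superrigidity theorem [Po] states that, for a Bernoulli action of a group with an infinite wq-normal subgroup having relative property (T), every measurable cocycle into a countable group is cohomologous to a group homomorphism. After replacing each $\psi_x$ by a measurably chosen translate, we therefore have
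$$\psi_{\gamma x}\sim\theta(\gamma)\psi_x$$
for a homomorphism $\theta:\Gamma\to\Lambda$.

Let $\Delta=\ker\theta$. For the action of Δ, the map $x\mapsto\psi_x$ is a nontrivial homomorphism into the spectrum of $C^{\otimes\Lambda}\cong C$. Suppose $\Delta\ne1$. Then Δ is nonamenable. Its representation on $L^2(X)\ominus\mathbb C$ is a multiple of the regular representation, so its action is ergodic with spectral gap. For $C=M_{2^\infty}$ this contradicts Lemma 6.1. For commutative $C$ it contradicts ergodicity. Hence θ is injective.

**An embedding gives a reduction.** Let $\Gamma\le\Lambda$. Since $C\cong C\otimes C$, we may write the coefficient algebra of $\mathcal A(\Lambda)$ as
$$C^{\otimes\Lambda}\otimes C^{\otimes\Lambda}=C^{\otimes\Gamma}\otimes D,\qquad D=C^{\otimes(\Lambda\setminus\Gamma)}\otimes C^{\otimes\Lambda}.$$
Choose inequivalent pure states $\alpha,\beta$ of $C$. Let χ be the product state on $D$ that equals β at the coordinates in Γ of the last factor, and α at all other coordinates. It is pure and Γ-invariant. The canonical expectation onto the crossed product by Γ, followed by the map induced by $\mathrm{id}\otimes\chi$, is a u.c.p. map $\Phi:\mathcal A(\Lambda)\to\mathcal A(\Gamma)$.

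For $\varphi\in P(\mathcal A(\Gamma))$, the state $\varphi\circ\Phi$ is a vector state of $\Pi_\varphi=\operatorname{Ind}_\Gamma^\Lambda(\pi_\varphi\otimes\pi_\chi)$. On the summand indexed by $g\Gamma$, the last factor $C^{\otimes\Lambda}$ acts as a multiple of the product representation with β on $g\Gamma$ and α elsewhere. These representations are disjoint for different cosets.

So an intertwiner from $\Pi_\varphi$ to $\Pi_{\varphi'}$ preserves the summands and is determined by its restriction to the summand indexed by Γ. Since $\pi_\chi$ is irreducible, that restriction has the form $a\otimes1$, where $a$ intertwines $\pi_\varphi$ and $\pi_{\varphi'}$. Conversely, every such $a$ gives an intertwiner. Hence $\Pi_\varphi$ is irreducible, and $\varphi\mapsto\varphi\circ\Phi$ is a continuous reduction. ∎

## 7. Admissible groups and the proof of Theorem B

Let $\mathcal O=\mathbb Z[\sqrt2]$ and $G=\mathcal O^2\rtimes SL_2(\mathcal O)$. Let $Z\cong\mathbb Z^2$ be the upper unipotent subgroup of $SL_2(\mathcal O)$. Let $Y$ be the semidirect product of $\mathcal Oe_1$ with the upper triangular subgroup.

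The group $Y$ is polycyclic and normalizes $Z$. Moreover,
$$Z\cap gZg^{-1}=1\qquad(g\in G\setminus Y).\tag{7}$$
Indeed, if $(a,q)$ conjugates a nontrivial element of $Z$ into $Z$, then $q$ is upper triangular and $a$ is fixed by a nontrivial upper unipotent matrix.

Let $F\le SL_2(\mathbb Z)$ be the principal congruence subgroup of level 3. It is free and of finite index. For a torsion-free abelian group $H$, put
$$P_H=Z\rtimes(F*H),$$
where $F$ acts on $Z\cong\mathbb Z^2$ in the standard way and $H$ acts trivially. Define
$$J_H=Y*_ZP_H,\qquad G_H=G*_ZP_H=G*_YJ_H .$$
Then $Z$ is normal in $J_H$, and $J_H/Z=(Y/Z)*F*H$.

Since $F*H$ acts trivially on $Z/3Z$, the reduction map $G\to SL_2(\mathcal O/3\mathcal O)$ extends to a homomorphism on $G_H$ that kills $F*H$. Let $\Gamma_H$ be its kernel. This is a normal subgroup of finite index containing $\mathcal O^2$ and $3Z\rtimes(F*H)$.

We use a standard trichotomy for actions on trees satisfying the distance condition in the definition of tameness [Osi]. A subgroup either fixes a vertex, or is virtually cyclic with a unique invariant axis, or contains a nonabelian free group.

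**Proposition 7.1.** *$\Gamma_H$ is admissible.*

*Proof.* Let $T$ be the Bass–Serre tree of $G*_YJ_H$.

*Tameness.* An element of finite order in $G_H$ is conjugate into $G$ or $P_H$. The group $P_H$ is torsion-free, and so is $G\cap\Gamma_H$, by Minkowski's lemma. Hence $\Gamma_H$ is torsion-free.

Edge stabilizers are polycyclic. The group $G$ is small because $SL_2(\mathcal O)$ is discrete in $SL_2(\mathbb R)^2$. The group $J_H$ is small because $J_H/Z$ is a free product of amenable groups. Smallness passes to subgroups.

Each vertex $w$ of type $J_H$ carries a conjugate $Z_w$ of $Z$. Since $Y\cap jYj^{-1}=Z$ for $j\in J_H\setminus Y$, an element fixing two edges at $w$ lies in $Z_w$. By (7), $Z_w\cap Z_{w'}=1$ when $d(w,w')=2$. A geodesic of length 5 has two such vertices in its interior. So we may take $k=4$.

*Amenable normal subgroups.* The action of $\Gamma_H$ is cocompact and $T$ has no leaves, so there is no proper invariant subtree. The tree is not a line. By the trichotomy, an amenable normal subgroup has a fixed subtree or an axis, and this is $\Gamma_H$-invariant. The subgroup must therefore fix all of $T$, so it is trivial.

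*The rigid chain.* The pair $(\mathbb Z^2\rtimes SL_2(\mathbb Z),\mathbb Z^2)$ has relative property (T), and this property survives intersecting both groups with a subgroup of finite index. Hence $(P_H,Z)$ has it. So does $(G,\mathcal O^2)$, since $\mathcal O^2=\mathbb Z^2\oplus\sqrt2\,\mathbb Z^2$.

Every element of $SL_2(\mathcal O)$ is a product of at most nine elementary matrices [MRS]. Thus $G$ is a product of finitely many copies of $\mathcal O^2$, of $Z$, and of one conjugate of $Z$. Uniform convergence of positive definite functions to 1 passes to finite products of sets. So $(G_H,G)$ has relative property (T), and
$$\mathcal O^2\le G\cap\Gamma_H\le\Gamma_H$$
is a rigid chain.

*wq-normality.* It suffices to show that a subgroup $\Delta\le\Gamma_H$ that contains $\mathcal O^2$, and contains the normalizer of each of its infinite subgroups, equals $\Gamma_H$.

Each vertex stabilizer in $\Gamma_H$ has an abelian normal subgroup, a conjugate of $\mathcal O^2$ or of $3Z$, that meets every incident edge stabilizer in an infinite group. So if Δ contains an edge stabilizer, it contains these abelian groups at both endpoints, and then both vertex stabilizers. Now Δ contains $G\cap\Gamma_H$, so by connectedness it contains all vertex stabilizers. These generate an infinite normal subgroup, whence $\Delta=\Gamma_H$. ∎

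**Proposition 7.2.** *If $H$ has infinite rank, then $\Gamma_H$ embeds in $\Gamma_{H'}$ if and only if $H$ embeds in $H'$.*

*Proof.* The "if" direction follows from normal forms in amalgams.

Conversely, let $\theta:\Gamma_H\to G_{H'}$ be injective, and put $P=3Z\rtimes(F*H)$. By the trichotomy, $\theta(3Z)\cong\mathbb Z^2$ fixes a vertex. Its fixed subtree is bounded and $\theta(P)$-invariant, so $\theta(P)$ fixes a vertex. Abelian subgroups of $G\le GL_5(\mathbb Z)$ have finite rank. So after conjugation, $\theta(P)\le J_{H'}$.

The image of $P$ in $(Y/Z)*F*H'$ is nonamenable and normalizes the image of $3Z$. In a free product of amenable groups, the normalizer of a nontrivial abelian subgroup is amenable, since it preserves that subgroup's unique fixed vertex or axis. Hence $\theta(3Z)\le Z$, necessarily with finite index.

As $H$ is torsion-free and meets $3Z$ trivially, $\theta(H)\cap Z=1$. So $H$ embeds in $(Y/Z)*F*H'$. By the Kurosh theorem and infinite rank, its image is conjugate into $H'$. ∎

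**Proof of Theorem B.** Put $B_H=\mathcal A(\Gamma_H)$ with $C=M_{2^\infty}$. For tempered duals use $C=C(2^{\mathbb N})$ instead. The first assertion follows from Theorem A and the two propositions.

For part 1, given a set $S$ of primes, put $H_S=\mathbb Z^{(\mathbb N)}\oplus\bigoplus_{p\in S}\mathbb Z[1/p]$. This group has a nonzero infinitely $p$-divisible element exactly when $p\in S$. So $H_S$ embeds in $H_{S'}$ exactly when $S\subseteq S'$.

For part 2, Calderoni and Thomas [CT] proved that every analytic quasi-order Borel reduces to embeddability of countable torsion-free abelian groups. To arrange infinite rank, apply their theorem to the quasi-order obtained by placing a non-Borel analytic quasi-order $R_0$ entirely below $R$. Embeddability between finite-rank groups is Borel, because an embedding is determined by the images of a maximal independent set. So some point of $R_0$ is sent to a group of infinite rank, and then so is every point of $R$. ∎

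## 8. Proof of Theorem C

By Osajda's theorem [Osa], there is a group Γ with a finite symmetric generating set $S$ whose Cayley graph contains a sequence of expanders $(V_j,\mathcal E_j)$ as subgraphs. Thus $|V_j|\to\infty$, and for some $\kappa\ge1$ every Hilbert-space-valued map $f$ on $V_j$ satisfies
$$\operatorname*{avg}_{g,h\in V_j}\|f(g)-f(h)\|^2\le\kappa\operatorname*{avg}_{(g,h)\in\mathcal E_j}\|f(g)-f(h)\|^2.\tag{8}$$

By (6), the orbit relation of its free Bernoulli shift $X$ reduces to the spectrum of a simple algebra. We show that every homomorphism $x\mapsto\varphi_x$ into the spectrum of an exact algebra $A$ is trivial. We may unitize $A$. Suppose the homomorphism is nontrivial. By ergodicity, every class then has null preimage.

**Distant states are almost orthogonal.** For states of $A$, put $\tau(\varphi,\psi)=1-\frac14\|\varphi-\psi\|^2$. This function is weak\* upper semicontinuous. It vanishes on inequivalent pure states, and equals $|\langle\xi,\eta\rangle|^2$ on vector states of one irreducible representation.

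By mixing, the law of $(\varphi_x,\varphi_{\gamma x})$ converges weakly to the product law as $\gamma\to\infty$. So $\int\tau(\varphi_x,\varphi_{\gamma x})\,d\mu\to0$, and hence
$$\int\operatorname*{avg}_{g,h\in V_j}\tau(\varphi_{g^{-1}x},\varphi_{h^{-1}x})\,d\mu\to0\qquad(j\to\infty).\tag{9}$$

**Choice of parameters.** Put $\varepsilon=1/(14\kappa)$. Equivalent pure states are conjugate by a unitary of $A$. By separability, there is a finite set Ω of unitaries such that, for each $s\in S$, with probability greater than $1-\varepsilon$ some $u\in\Omega$ satisfies
$$\tau\big(\varphi_x(u^*\cdot u),\varphi_{s^{-1}x}\big)>1-\varepsilon .$$
Call an edge $(g,gs)$ *good for $x$* if this holds at the point $g^{-1}x$.

By exactness, a faithful unital representation $A\subseteq B(\ell^2)$ is a nuclear map [BO, Theorem 3.9.1]. So it is within ε on Ω of a composition of u.c.p. maps through some matrix algebra $M_r$. By Arveson's theorem, every unital representation π of $A$ extends to a u.c.p. map on $B(\ell^2)$. Therefore every π is within ε on Ω of a u.c.p. map θ of rank at most $r^2$, with $r$ independent of π.

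By (9) and Markov's inequality, we can fix $j$ and $x$ such that at most a fraction $3\varepsilon$ of the edges in $\mathcal E_j$ are bad, and the average in (9) is less than $1/(16r^2)$. Let $\xi_g\in H_x$ be a unit vector representing $\varphi_{g^{-1}x}$. The density matrix $\varrho=\operatorname{avg}_{h\in V_j}\xi_h\xi_h^*$ then satisfies
$$\|\varrho\|_2<\frac1{4r}.\tag{10}$$

**The contradiction.** Take θ as above for $\pi_x$, with Stinespring form $\theta=W^*\rho(\cdot)W$. Put $\mathcal P=\rho(A)''$ and $\zeta_g=(W\xi_g)^\natural$.

On a good edge $(g,h)$ we have $\mathsf F_{\mathcal P}(W\xi_g,W\xi_h)\ge1-2\varepsilon$. So (1) gives $\|\zeta_g-\zeta_h\|^2\le8\varepsilon$. On any edge this quantity is at most 2, so its average over edges is at most $14\varepsilon$. By (8),
$$\operatorname*{avg}_{g,h\in V_j}\langle\zeta_g,\zeta_h\rangle\ge\tfrac12 .$$

Let $q_g$ be the projection onto $\theta(A)\xi_g$, a space of dimension at most $r^2$. By (1),
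$$\langle\zeta_g,\zeta_h\rangle\le\sup_{\|a\|\le1}|\langle\theta(a)\xi_g,\xi_h\rangle|\le\|q_g\xi_h\| .$$
Consequently
$$\tfrac14\le\operatorname*{avg}_{g,h}\|q_g\xi_h\|^2=\operatorname*{avg}_g\operatorname{Tr}(q_g\varrho)\le r\|\varrho\|_2,$$
which contradicts (10). So every homomorphism is trivial, and since orbits are null, none is a reduction.

Finally, every separable unital C\*-algebra is a quotient of $C^*(F_\infty)$, so every spectrum reduces to that of $C^*(F_\infty)$. This gives the last assertion of the theorem. ∎
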